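\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cD}{\mathcal{D}}
\DeclareMathOperator{\lev}{lev}

\title{Dimers, electrical networks and Gromov-Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a Littlewood-Richardson rule for the small quantum cohomology ring of the Grassmannian in terms of honeycomb dimer configurations on the cylinder, or equivalently cylindric tableaux. The rule holds for all Schubert classes and all degrees. It comes from an explicit piecewise linear rectification map, built from spanning trees of an electrical network, which turns the dimer configurations into a crystal whose components are counted by Gromov-Witten invariants. The same method extends the Lam-Postnikov-Pylyavskyy inequalities, recently proved by Speyer, from Littlewood-Richardson coefficients to Gromov-Witten invariants.
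\end{abstract}

\section{Dimer configurations and skeps}

Korff \cite[Thm 3]{korff2017} identified the number of honeycomb dimer configurations on a cylinder with the quantum Kostka numbers, which describe the product of a Schubert class with a sequence of Chern classes. This paper extends his theorem to products of arbitrary Schubert classes (Theorem \ref{thm:LR}). That amounts to a Littlewood-Richardson rule for cylindric tableaux, which was still listed as missing in \cite{GKM}. The main step is a bijection playing the role of jeu de taquin (Theorem \ref{thm:rect}). A variant of it gives inequalities between Gromov-Witten invariants (Theorem \ref{thm:LPP}). Other positive formulae, including the recent polytopes of Fei \cite{fei}, are discussed at the end.

Fix integers $2\le k<n$ and put $\ell=n-k$. As in \cite{korff2017}, the set $\Pi_{k,n}$ of partitions in the $k\times\ell$ box is identified with the binary strings of length $n$ having $k$ ones, the ones of $\mu$ being at the positions $\mu_a+k+1-a$. Take the honeycomb lattice on a cylinder with circumference $n$ and $m$ rows. For $\mu,\nu\in\Pi_{k,n}$ and $\alpha\in\Z_{\ge0}^m$, let $\Gamma_\alpha(\mu,\nu)$ be the set of dimer configurations with bottom string $\mu$, top string $\nu$, and $\alpha_p$ horizontal dimers in the $p$th row from the bottom. We call $\alpha$ the \emph{weight} and $d=(|\alpha|+|\mu|-|\nu|)/n$ the \emph{degree} of such a configuration.

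We use the standard encoding by non-intersecting paths \cite{korff2014,korff2017}. A row of the lattice is a closed zigzag of $2n$ edges. The dimers entering it from below and leaving it above must alternate around the cylinder, and they force the rest of the row. So there are $k$ paths. In every row each path advances by the number of horizontal dimers it meets, and it stops short of the place where the next path entered. To express this in coordinates, write $|\mu|=\sum_a\mu_a$ for $\mu\in\Z^k$, set
\[
\cA=\{\mu\in\Z^k:\mu_1\ge\dots\ge\mu_k\ge\mu_1-\ell\},
\]
and write $\mu\prec\kappa$ if
\begin{equation}\label{interlace}
\kappa_1\ge\mu_1\ge\kappa_2\ge\mu_2\ge\dots\ge\kappa_k\ge\mu_k\ge\kappa_1-\ell .
\end{equation}
This forces $\mu,\kappa\in\cA$. Let $\cT_m(\rho/\mu)$ be the set of chains $\mu=\kappa^0\prec\dots\prec\kappa^m=\rho$, with weight $\alpha_p=|\kappa^p|-|\kappa^{p-1}|$. These are the \emph{cylindric tableaux} of \cite{GK,postnikov}. Lift the paths to the plane, and let $\kappa^p_a+k+1-a$ be their positions after $p$ rows. This identifies the configurations of degree $d$ from $\mu$ to $\nu$, preserving weights, with $\cT_m(\nu[d]/\mu)$. Here
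\[
\nu[1]=(\nu_k+\ell+1,\ \nu_1+1,\dots,\nu_{k-1}+1)
\]
and $\nu[d]$ is the $d$-fold iterate.

\subsection{Skeps and their level}

Skeps were introduced by Speyer \cite{speyer} as a model for classical Littlewood-Richardson coefficients. Let $\Delta=\{(i,j)\in\Z^2:0\le i\le j\le k\}$, with \emph{boundary points} $v_r=(0,r)$ and $v_{k+r}=(r,k)$ for $0\le r\le k$. An \emph{array} is a function $h:\Delta\to\Z$ with $h(0,0)=0$. Put
\begin{align*}
z_r&=h(v_r)-h(v_{r-1}) &&(1\le r\le 2k),\\
u_{ij}&=h(i,j)-h(i,j-1) &&(0\le i<j\le k),\\
w_{ij}&=h(i,j)-h(i-1,j) &&(1\le i\le j\le k),\\
t_{ij}&=h(i,j-1)+h(i-1,j)-h(i-1,j-1)-h(i,j) &&(1\le i<j\le k).
\end{align*}
The array has \emph{type} $(\mu,\lambda;\rho)$ if
\[
(z_1,\dots,z_{2k})=(\mu_1,\lambda_1,\dots,\mu_k,\lambda_k),\qquad \rho_i=h(i,i)-h(i-1,i-1).
\]
Then $|\rho|=|\mu|+|\lambda|$. The array is a \emph{skep} if
\begin{equation}\label{skep}
u_{i\pm1,j+1}\le u_{ij},\qquad w_{i+1,j\pm1}\le w_{ij},\qquad h(1,k-1)\le h(0,k)
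\end{equation}
whenever both sides are defined. In Speyer's coordinates, $h(i,j)=g_{k-j,i}$.

We add one statistic. A \emph{Schr\"oder path} starts at a point $(p,p)$ with $1\le p<k$, stays in the region $i<j$ afterwards, and ends at $(k-1,k)$. Its steps are $(1,0)$, $(0,1)$ and $(1,1)$. For such a path $\pi$, let $\pi^\circ$ be the set of points which it enters by a step $(1,0)$ or $(0,1)$. The \emph{level} of $h$ is
\begin{equation}\label{level}
\lev(h)=z_1-z_{2k}+\max_\pi\sum_{(i,j)\in\pi^\circ}t_{ij}.
\end{equation}
Denote by $\cS(\mu,\lambda;\rho)$ the set of skeps of type $(\mu,\lambda;\rho)$ with $\lev(h)\le\ell$.

For example, let $k=3$, $\mu=\lambda=(2,1,0)$ and $\rho=(3,2,1)$. The only free entry is $h(1,2)$, and \eqref{skep} allows the values $5$ and $4$. The level is $2+\max(t_{12},t_{23},t_{12}+t_{13}+t_{23})=7-h(1,2)$, so the two skeps have levels $2$ and $3$.

\begin{Prop}\label{prop:unit}
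Let $\rho\in\cA$ and $\kappa\in\Z^k$. The set $\cS(\kappa,0;\rho)$ is empty unless $\kappa=\rho$. In that case its only element is $h_\rho(i,j)=\rho_1+\dots+\rho_{\lceil (i+j)/2\rceil}$.
\end{Prop}

\begin{proof}
Let $h\in\cS(\kappa,0;\rho)$, and for $1\le i<j\le k$ put
\[
b_{ij}=h(i-1,j)-h(i,j-1)=u_{ij}-w_{ij}=u_{i-1,j}-w_{i,j-1}.
\]
By \eqref{skep} we have $b_{1k}\ge0$, $b_{ij}-b_{i,j+1}=u_{ij}-u_{i-1,j+1}\ge0$ and $b_{i+1,j}-b_{ij}=w_{ij}-w_{i+1,j-1}\ge 0$. So all $b_{ij}\ge0$. When $i+j$ is even, \eqref{skep} also gives
\[
u_{ij}\le u_{0,j-i}=z_{j-i}=0,\qquad w_{ij}\ge w_{i+k-j,k}=z_{2k+i-j}=0 .
\]
Whatever the parity of $i+j$, one of the two expressions for $b_{ij}$ now shows $b_{ij}\le0$. Hence $h(i,j)=h(v_{i+j})$ everywhere, which gives $\kappa=\rho$ and $h=h_\rho$.

Conversely, $h_\rho$ has $u_{ij}=w_{ij}=z_{i+j}$ and $z_{r+2}\le z_r$, so it is a skep. A step of a Schr\"oder path from $i+j=r$ to $i+j=r+1$ contributes $z_r-z_{r+1}$. A diagonal step from $i+j=r$ contributes $0\le z_r-z_{r+2}$. The total is at most $z_{2p}-z_{2k-1}=-\rho_k$, and so $\lev(h_\rho)\le\rho_1-\rho_k\le\ell$.
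\end{proof}

\section{Electrical networks}

Discrete holomorphic functions on planar networks go back to Duffin \cite{duffin}; see also \cite{mercat}. We use them to lift the inequalities defining $\cS(\mu,\lambda;\rho)$ to positive Laurent polynomials, in the spirit of the potentials of Berenstein and Kazhdan \cite{BK}.

For a subtraction-free rational function $F$, let
\[
[F](y_1,y_2,\dots)=\lim_{N\to\infty}\log_N F(N^{y_1},N^{y_2},\dots)
\]
be its \emph{tropicalisation}. It is computed by replacing $(+,\times,/)$ with $(\max,+,-)$. It respects identities, inequalities and composition, and it sends integer points to integers.

Let $H:\Delta\to\R_{>0}$. Write $Z_r,U_{ij},W_{ij},T_{ij}$ for the multiplicative versions of $z_r,u_{ij},w_{ij},t_{ij}$, so that $U_{ij}=H(i,j)/H(i,j-1)$ and $T_{ij}=U_{i-1,j}/U_{ij}$. Put $Z_{2k+1}=Z_1$. For $1\le r<k$ define
\begin{align*}
F_r&=\sum_{i=1}^{r}\frac{U_{i,r+1}}{U_{i-1,r}}+\sum_{i=1}^{r-1}\frac{U_{i-1,r+1}}{U_{ir}},
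&F_k&=\frac{H(1,k-1)}{H(0,k)}=\frac{Z_{k+1}}{Z_k}\,T_{1k},\\
F_{k+r}&=\sum_{j=r}^{k-1}\frac{W_{r+1,j+1}}{W_{rj}}+\sum_{j=r+2}^{k}\frac{W_{r+1,j-1}}{W_{rj}},
&F_{2k}&=\frac{Z_1}{Z_{2k}}\sum_\pi\prod_{(i,j)\in\pi^\circ}T_{ij}.
\end{align*}
By construction,
\begin{equation}\label{trop}
h\text{ is a skep}\iff[F_r](h)\le0\ \text{ for }1\le r<2k,\qquad\quad \lev(h)=[F_{2k}](h).
\end{equation}

For $1\le i<j\le k$, the \emph{square} $(i,j)$ has the corners $A=(i-1,j-1)$, $B=(i,j-1)$, $C=(i,j)$, $D=(i-1,j)$, in counterclockwise order. Call $g:\Delta\to\R$ \emph{holomorphic for $H$} if it is constant on the diagonal $i=j$ and on every square
\begin{equation}\label{CR}
g_C-g_A=(-1)^{i+j}\,T_{ij}\,(g_B-g_D).
\end{equation}
The values at $v_0,\dots,v_k$ can be chosen freely and determine the others recursively. So the holomorphic functions form a space of dimension $k+1$. We write $g_r=g(v_r)$. Since $g_0=g_{2k}$, we read this index modulo $2k$.

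The first observation is that each $F_r$ is a boundary value of a holomorphic function.

\begin{Prop}\label{prop:test}
Let $1\le r\le 2k$. Put $\varepsilon=1$ if $r\le k$ and $\varepsilon=-1$ otherwise, and let $I_r=\{v_{r-\varepsilon},v_{r-2\varepsilon},\dots,v_{r-k\varepsilon}\}$, with indices modulo $2k$. Every holomorphic $g$ vanishing on $I_r$ satisfies
\begin{equation}\label{test}
g_{r+\varepsilon}=\varepsilon(-1)^r\,\frac{Z_r}{Z_{r+1}}\,F_r\;g_r ,
\end{equation}
and there is such a $g$ with $g_r=1$.
\end{Prop}

\begin{proof}
First let $r=2k$. Then $I_r=\{v_1,\dots,v_k\}$, so existence is clear. The function $\tilde g(i,j)=(-1)^{(j-i)(j-i+1)/2}g(i,j)$ satisfies $\tilde g_C=\tilde g_A+T_{ij}(\tilde g_B+\tilde g_D)$. It equals $g_0$ on the diagonal and vanishes on $I_r$. Iterating the recursion gives $-g_{2k-1}=\tilde g(k-1,k)=g_0\sum_\pi\prod_{\pi^\circ}T_{ij}$, which is \eqref{test}.

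Next let $r\le k$. Then $g$ vanishes on the diagonal, at $v_0,\dots,v_{r-1}$ and at $v_{k+r},\dots,v_{2k}$. Solving \eqref{CR} for $g_C$ shows that $g=0$ on the triangle $j\le r-1$. Solving it for $g_A$ shows that $g=0$ on the triangle $i\ge r$. Define signs by $\eta_0=1$ and $\eta_i=(-1)^{i+r+1}\eta_{i-1}$. The squares $(i,r)$ give
\[
g(i,r)=\eta_i\,\frac{Z_r}{U_{ir}}\,g_r\qquad(0\le i<r).
\]
For $r=k$ the case $i=1$ is \eqref{test}. For $r<k$ put $\xi_i=\eta_iU_{i,r+1}\,g(i,r+1)$. Multiplying \eqref{CR} on the square $(i,r+1)$ by $\eta_iU_{i,r+1}$ gives
\[
\xi_{i-1}+\xi_i=(-1)^{i+r+1}Z_r\,g_r\Bigl(\frac{U_{i,r+1}}{U_{i-1,r}}+\frac{U_{i-1,r+1}}{U_{ir}}\Bigr)\qquad(1\le i\le r),
\]
where the second fraction is absent for $i=r$. Since $\xi_r=0$ and $\xi_0=Z_{r+1}g_{r+1}$, the alternating sum of these equations is \eqref{test}.

By dimension, some nonzero holomorphic $g$ vanishes on $I_r$. If $g_r$ were zero, then \eqref{test} for $r,r+1,\dots,k-1$ in turn would give $g_0=\dots=g_k=0$, and so $g=0$. This proves existence for $r\le k$.

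Finally let $k<r<2k$. Put $H^\dagger(i,j)=H(k-j,k-i)$ and $g^\dagger(i,j)=(-1)^{i+j}g(k-j,k-i)$. Then $g^\dagger$ is holomorphic for $H^\dagger$ exactly when $g$ is holomorphic for $H$. Moreover $F_{2k-r}(H^\dagger)=F_r(H)$ and $Z^\dagger_{p}=1/Z_{2k+1-p}$. So the claim follows from the previous case.
\end{proof}

Now identify all diagonal points with one vertex $v_0=v_{2k}$. In each square draw the edge $BD$ with conductance $T_{ij}$ and the edge $AC$ with conductance $1/T_{ij}$. The resulting network has two connected components, formed by the \emph{even} and the \emph{odd} vertices according to the parity of $i+j$. Indeed, the edges $BD$ lead from every vertex to the diagonal or to some $(i,i+1)$, and the latter vertices are joined by edges $AC$. Let $(Lg)(p)=\sum_{p'}c_{pp'}(g(p)-g(p'))$ be the Laplacian, where $c$ denotes conductance. Every holomorphic $g$ satisfies
\begin{equation}\label{laplace}
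(Lg)(v_r)=(-1)^r(g_{r+1}-g_{r-1}),\qquad Lg=0\ \text{ at all other vertices}.
\end{equation}
To see this, let $p$ be a corner of a square, with predecessor $p^-$ and successor $p^+$. By \eqref{CR}, the square contributes $\pm(g(p^-)-g(p^+))$ to $(Lg)(p)$, with the plus sign for even $p$. These contributions telescope around each vertex, because $g$ is constant on the diagonal.

\subsection{Moutard transformation and rectification}

Multiplying $H$ by a holomorphic function is the discrete Moutard transformation of Nimmo and Schief \cite{NS}. The construction of $\phi$ in the next proof is the standard one. What we need is its effect \eqref{moutard} on the functions $F_r$.

\begin{Prop}\label{prop:moutard}
Let $\theta$ be positive and holomorphic for $H$. Then $1/\theta$ is holomorphic for $H\theta$, and for $1\le r\le2k$
\begin{equation}\label{moutard}
F_r(H\theta)=F_r(H)+(-1)^r\,\frac{Z_{r+1}}{Z_r}\cdot\frac{\theta_{r-1}-\theta_{r+1}}{\theta_r}.
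\end{equation}
\end{Prop}

\begin{proof}
Fix a square and put $\tau=(-1)^{i+j}T_{ij}$. Passing to $H\theta$ multiplies $\tau$ by $\theta_B\theta_D/(\theta_A\theta_C)$. So a function $\phi/\theta$ satisfies \eqref{CR} for $H\theta$ if and only if
\begin{equation}\label{phiCR}
\theta_A\phi_C-\theta_C\phi_A=\tau\,(\theta_D\phi_B-\theta_B\phi_D).
\end{equation}
For constant $\phi$ this is \eqref{CR} for $\theta$, which proves the first claim.

Let $g$ be holomorphic for $H$. Define $\phi$ on $\Delta$, up to a constant, by
\[
\phi(p')-\phi(p)=\theta(p)g(p')-\theta(p')g(p)
\]
for all points $p,p'$ at distance one. This is consistent, since the two routes from $A$ to $C$ give
\[
\theta_B(g_C-g_A)-g_B(\theta_C-\theta_A)=\tau(\theta_Dg_B-\theta_Bg_D)=\theta_D(g_C-g_A)-g_D(\theta_C-\theta_A).
\]
The two increments along $(i-1,i-1),(i-1,i),(i,i)$ cancel, so $\phi$ is constant on the diagonal. To check \eqref{phiCR} we may assume $\phi_A=0$, and then both sides equal $\tau\theta_A(\theta_Dg_B-\theta_Bg_D)$. Hence $g'=\phi/\theta$ is holomorphic for $H\theta$.

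Now take $g$ from Proposition \ref{prop:test} with $g_r=1$. Then $\phi$ is constant on $I_r$, and we choose it to vanish there. This gives $\phi_r=\theta_{r-\varepsilon}$ and $\phi_{r+\varepsilon}=\theta_{r-\varepsilon}+\theta_rg_{r+\varepsilon}-\theta_{r+\varepsilon}$. Writing $Z'$ for the boundary ratios of $H\theta$, we get
\[
\frac{g'_{r+\varepsilon}}{g'_r}=\frac{\theta_r^2}{\theta_{r-1}\theta_{r+1}}\Bigl(g_{r+\varepsilon}+\varepsilon\,\frac{\theta_{r-1}-\theta_{r+1}}{\theta_r}\Bigr),\qquad
\frac{Z'_r}{Z'_{r+1}}=\frac{\theta_r^2}{\theta_{r-1}\theta_{r+1}}\cdot\frac{Z_r}{Z_{r+1}}.
\]
Applying \eqref{test} to $g$ and to $g'$ yields \eqref{moutard}.
\end{proof}

We select $\theta$ by a boundary condition. Given $S\in\R_{>0}^k$, replace each edge of the network by two opposite arcs, both weighted by its conductance. For $1\le a\le k$ add an arc $v_{2a-1}\to v_{2a+1}$ of weight $1/S_a$ and an arc $v_{2a}\to v_{2a-2}$ of weight $S_a$. For a vertex $p$, consider the spanning trees of its component with all arcs directed towards $p$. Let $R(p)$ be the sum over these trees of the product of their arc weights.

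\begin{Prop}\label{prop:trees}
There is exactly one holomorphic $\theta$ with $\theta_0=1$ and $\theta_{2a-1}=S_a\theta_{2a}$ for $1\le a\le k$. It is
\begin{equation}\label{trees}
\theta(p)=\frac{R(p)}{R(v_0)}\quad(p\text{ even}),\qquad
\theta(p)=S_k\,\frac{R(p)}{R(v_{2k-1})}\quad(p\text{ odd}).
\end{equation}
\end{Prop}

\begin{proof}
The $k$ homogeneous conditions have a nonzero holomorphic solution by dimension. By \eqref{laplace}, any solution satisfies
\[
(L\theta)(v_{2a-1})=\frac{\theta_{2a-3}}{S_{a-1}}-\frac{\theta_{2a-1}}{S_a},\qquad
(L\theta)(v_{2a})=S_{a+1}\theta_{2a+2}-S_a\theta_{2a},
\]
with $a$ read modulo $k$, and $L\theta=0$ elsewhere. On each component these are the stationarity equations of the irreducible Markov chain whose jump rates are the arc weights. By the directed matrix-tree theorem \cite{chaiken}, their solutions are the multiples of $R$. The condition $\theta_{2k-1}=S_k\theta_0$ fixes the ratio of the two multiples.
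\end{proof}

Formula \eqref{trees} is subtraction-free. For $s\in\Z^k$ we can therefore define a map on arrays by
\[
\cM_s(h)=h+[\theta](h,s).
\]
Concretely, $[R(p)]$ is the maximal weight of a spanning tree directed towards $p$, for the additive arc weights $\pm t_{ij}$ and $\pm s_a$. It can be computed in polynomial time \cite{edmonds}. By Proposition \ref{prop:moutard}, the function $1/\theta$ solves the boundary problem for $H\theta$ and $1/S$. Hence $\cM_s$ is a bijection with inverse $\cM_{-s}$.

The next statement moves one row of dimers from one factor of a product to the other.

\begin{Prop}\label{prop:switch}
Let $\lambda,\mu,\rho\in\cA$. The map $\cM_{\lambda-\mu}$ restricts to a bijection
\begin{equation}\label{switch}
\bigsqcup_{\kappa:\ \mu\prec\kappa}\cS(\kappa,\lambda;\rho)\longrightarrow\bigsqcup_{\kappa':\ \lambda\prec\kappa'}\cS(\kappa',\mu;\rho),
\end{equation}
under which $|\kappa'|-|\lambda|=|\kappa|-|\mu|$. In particular, it restricts to a bijection
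\begin{equation}\label{commute}
\cS(\mu,\lambda;\rho)\longrightarrow\cS(\lambda,\mu;\rho).
\end{equation}
\end{Prop}

\begin{proof}
Let $h$ be any array of type $(\kappa,\lambda;\rho)$. Put $s=\lambda-\mu$ and $h'=\cM_s(h)$. The diagonal is unchanged and $z'_{2a}=z_{2a}-s_a=\mu_a$. So $h'$ has type $(\kappa',\mu;\rho)$ for some $\kappa'$, and $|\kappa'|+|\mu|=|\rho|=|\kappa|+|\lambda|$.

Put $\bar r=r-(-1)^r$. Equation \eqref{moutard} can be written without subtraction as
\[
F_r(H)+\frac{Z_{r+1}}{Z_r}\,\frac{\theta_{\bar r}}{\theta_r}=F_r(H\theta)+\frac{Z'_{r+1}}{Z'_r}\,\frac{\theta_r}{\theta_{\bar r}}.
\]
Here $\theta_{\bar r}/\theta_r$ equals $1/S_a$ for $r=2a-1$ and $S_a$ for $r=2a$. With $\kappa_{k+1}=\kappa_1$ and $\kappa'_{k+1}=\kappa'_1$, tropicalisation gives
\begin{align*}
\max\{[F_{2a-1}](h),\ \mu_a-\kappa_a\}&=\max\{[F_{2a-1}](h'),\ \lambda_a-\kappa'_a\},\\
\max\{[F_{2a}](h),\ \kappa_{a+1}-\mu_a\}&=\max\{[F_{2a}](h'),\ \kappa'_{a+1}-\lambda_a\}.
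\end{align*}
Require these $2k$ numbers to be at most $0$, except the one involving $F_{2k}$, which must be at most $\ell$. By \eqref{interlace} and \eqref{trop}, on the left this says that $\mu\prec\kappa$ and $h\in\cS(\kappa,\lambda;\rho)$. On the right it says that $\lambda\prec\kappa'$ and $h'\in\cS(\kappa',\mu;\rho)$. So \eqref{switch} is well defined, and exchanging $\lambda$ and $\mu$ gives its inverse. The part with $|\kappa|=|\mu|$ is \eqref{commute}.
\end{proof}

We can now define the \emph{rectification} of a chain $\gamma=(\kappa^0\prec\dots\prec\kappa^m)\in\cT_m(\rho/\mu)$. Start with $\lambda^0=0$ and $h=h_\rho$. For $p=0,1,\dots,m-1$, when $h$ has type $(\kappa^{m-p},\lambda^p;\rho)$, do the following.
\begin{enumerate}
\item[(a)] Apply $\cM_s$ with $s=\lambda^p-\kappa^{m-p-1}$. The result has type $(\lambda^{p+1},\kappa^{m-p-1};\rho)$, and this defines $\lambda^{p+1}$.
\item[(b)] Apply $\cM_s$ with $s=\kappa^{m-p-1}-\lambda^{p+1}$. The result is the new $h$, of type $(\kappa^{m-p-1},\lambda^{p+1};\rho)$.
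\end{enumerate}
Let $P(\gamma)=(\lambda^0,\dots,\lambda^m)$ and let $Q(\gamma)$ be the final array.

\begin{Thm}[Rectification on the cylinder]\label{thm:rect}
For all $\mu,\rho\in\cA$ and $m\ge1$, the map $\gamma\mapsto(P(\gamma),Q(\gamma))$ is a bijection
\[
\cT_m(\rho/\mu)\longrightarrow\bigsqcup_{\lambda\in\cA}\cT_m(\lambda/0)\times\cS(\mu,\lambda;\rho).
\]
If $\gamma$ has weight $(\alpha_1,\dots,\alpha_m)$, then $P(\gamma)$ has weight $(\alpha_m,\dots,\alpha_1)$.
\end{Thm}

\begin{proof}
Let $X_p$ be the set of triples formed by a chain $\mu=\kappa^0\prec\dots\prec\kappa^{m-p}$, a chain $0=\lambda^0\prec\dots\prec\lambda^p$, and an element of $\cS(\kappa^{m-p},\lambda^p;\rho)$. Proposition \ref{prop:unit} identifies $X_0$ with $\cT_m(\rho/\mu)$, and $X_m$ is the target. Fix $\kappa^0,\dots,\kappa^{m-p-1}$ and $\lambda^0,\dots,\lambda^p$. Then step (a) is the bijection \eqref{switch} and step (b) is the bijection \eqref{commute}. Together they map $X_p$ bijectively onto $X_{p+1}$, with $|\lambda^{p+1}|-|\lambda^p|=\alpha_{m-p}$.
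\end{proof}

The height $m$ is unrestricted here. So Theorem \ref{thm:rect} is a bijective proof that skew cylindric Schur functions expand positively in straight ones. This was conjectured by McNamara \cite{mcnamara} and proved by Lee \cite{lee}; other proofs are in \cite{KP,dobner}.

\section{Quantum cohomology and crystals of dimers}

The genus zero, three-point Gromov-Witten invariants $C_{\lambda\mu}^{\nu,d}$ of the Grassmannian are the structure constants of $qH^*(\mathrm{Gr}_k(\mathbb{C}^n))$ in the Schubert basis,
\[
\sigma_\mu*\sigma_\lambda=\sum_{d\ge0,\ \nu\in\Pi_{k,n}}q^d\,C_{\lambda\mu}^{\nu,d}\,\sigma_\nu .
\]
The only fact about them that we need is Postnikov's theorem on toric Schur functions \cite{postnikov}. For $\mu,\nu\in\Pi_{k,n}$ and $d\ge0$, with $\alpha(\gamma)$ the weight of $\gamma$, it states that
\begin{equation}\label{toric}
\sum_{\gamma\in\cT_k(\nu[d]/\mu)}x^{\alpha(\gamma)}=\sum_{\lambda\in\Pi_{k,n}}C_{\lambda\mu}^{\nu,d}\,s_\lambda(x_1,\dots,x_k).
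\end{equation}

Let $m\le k$. In a chain $0=\lambda^0\prec\dots\prec\lambda^m$ each $\lambda^p$ is a partition with at most $p$ nonzero parts. So $\lambda^p_k=0$ for $p<m$, and the last inequality in \eqref{interlace} only says that $\lambda^{p+1}_1\le\ell$. These chains are therefore the ordinary semistandard tableaux with entries at most $m$ and shape in $\Pi_{k,n}$. Call a dimer configuration $\gamma$ of height $m\le k$ a \emph{Littlewood-Richardson configuration} if the shape of the tableau $P(\gamma)$ equals the weight of $\gamma$.

\begin{Thm}[Littlewood-Richardson rule for dimers]\label{thm:LR}
Let $\mu,\nu\in\Pi_{k,n}$, $d\ge0$ and $1\le m\le k$.
\begin{enumerate}
\item[(i)] If $\lambda=(\lambda_1,\dots,\lambda_m)\in\Pi_{k,n}$ and $|\lambda|+|\mu|-|\nu|=nd$, then
\[
C_{\lambda\mu}^{\nu,d}=\bigl|\{\gamma\in\Gamma_\lambda(\mu,\nu):\gamma\text{ is Littlewood-Richardson}\}\bigr|=|\cS(\mu,\lambda;\nu[d])| .
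\]
\item[(ii)] Let the Kashiwara operators $e_p,f_p$, $1\le p<m$, act on $P(\gamma)$ and fix $Q(\gamma)$. This makes the configurations of height $m$ and degree $d$ from $\mu$ to $\nu$ into a $\mathfrak{gl}_m$-crystal, with weights read from the top row down. It has $C_{\lambda\mu}^{\nu,d}$ components of highest weight $\lambda$. Its lowest weight vertices are the Littlewood-Richardson configurations. The operators $e_p,f_p$ change only the top $p+1$ rows.
\item[(iii)] Let $\lambda^{(1)},\dots,\lambda^{(r)}\in\Pi_{k,n}$ be nonempty partitions, and let $\alpha$ be the concatenation of their nonzero parts. Suppose that $|\alpha|+|\mu|-|\nu|=nd$. Cut the cylinder into $r$ slabs, one for the rows of each $\lambda^{(i)}$. Then the coefficient of $q^d\sigma_\nu$ in
\[
\sigma_\mu*\sigma_{\lambda^{(1)}}*\dots*\sigma_{\lambda^{(r)}}
\]
is the number of $\gamma\in\Gamma_\alpha(\mu,\nu)$ all of whose slabs are Littlewood-Richardson.
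\end{enumerate}
\end{Thm}

\begin{proof}
By Theorem \ref{thm:rect} at height $k$, the left side of \eqref{toric} equals
\[
\sum_{\lambda\in\Pi_{k,n}}|\cS(\mu,\lambda;\nu[d])|\;s_\lambda(x_k,\dots,x_1).
\]
These Schur polynomials are symmetric and linearly independent, so $C_{\lambda\mu}^{\nu,d}=|\cS(\mu,\lambda;\nu[d])|$. There is exactly one semistandard tableau of shape $\lambda$ and weight $(\lambda_m,\dots,\lambda_1)$. So by Theorem \ref{thm:rect} at height $m$, the map $Q$ is a bijection from the Littlewood-Richardson configurations in $\Gamma_\lambda(\mu,\nu)$ onto $\cS(\mu,\lambda;\nu[d])$. This proves (i).

The tableaux of shape $\lambda$ form the connected crystal of highest weight $\lambda$, and the tableau just mentioned is its lowest weight vertex. So the components in (ii) are the fibres of $Q$, and (i) counts them. The operators $e_p,f_p$ change only the member $\lambda^p$ of the chain $P(\gamma)$. The inverse steps $X_m\to\dots\to X_{p+1}$ do not use $\lambda^p$, and they produce $\kappa^0,\dots,\kappa^{m-p-1}$. Hence the bottom $m-p-1$ rows are unchanged.

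For (iii), apply (i) to each slab and sum over the binary strings between the slabs.
\end{proof}

A slab of height one always rectifies to a single row, so it is always Littlewood-Richardson. When every $\lambda^{(i)}$ has one part, (iii) therefore reduces to Korff's identity $K_{\nu/d/\mu,\alpha}=|\Gamma_\alpha(\mu,\nu)|$. Through his bijection \cite[Thm 2]{korff2017}, part (i) also selects $C_{\lambda\mu}^{\nu,d}$ of the vertices in the subset $B_\lambda(\mu,\nu)$ of a Kirillov-Reshetikhin crystal.

As an example take $k=2$. Then \eqref{trees} gives $\kappa'_1=\kappa_1+s_1+\max(s_2,t_{12})-\max(s_1,t_{12})$ in \eqref{switch}. Let $n=4$, $\mu=(2,1)$, $\nu=(1,0)$ and $d=1$, so that $\nu[1]=(3,2)$. There are two configurations of weight $(1,1)$, with $\kappa^1=(3,1)$ and $\kappa^1=(2,2)$. Both have $\lambda^1=(1,0)$, and the next step (a) has $s=(-1,-1)$. They rectify to the shapes $(2)$ and $(1,1)$ respectively. So the quantum Kostka number is $2$, while the Gromov-Witten invariant for $\lambda=(1,1)$ is $1$.

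The number $C_{\lambda\mu}^{\nu,d}$ is also the $\widehat{\mathfrak{sl}}_k$ fusion coefficient at level $\ell$ for the weights $\mu,\lambda$ and $\nu[d]$; see \cite{dobner}. As \eqref{skep} and \eqref{level} do not involve $\ell$, the levels of the skeps of a given type are the threshold levels in the sense of \cite{BCLM}. For large $\ell$, the second formula in (i) becomes Speyer's rule \cite{speyer}.

\subsection{Inequalities between Gromov-Witten invariants}

Lam, Postnikov and Pylyavskyy conjectured that a product $s_\lambda s_\mu$ increases, in the sense of Schur positivity, when $\lambda$ and $\mu$ move towards each other with their sum fixed. They proved special cases in \cite{LPP}, and Speyer proved the conjecture in \cite{speyer}. His theorem is the degree zero part of the following one.

\begin{Thm}[Quantum Lam-Postnikov-Pylyavskyy inequalities]\label{thm:LPP}
Let $\lambda,\mu,\tilde\lambda,\tilde\mu\in\Pi_{k,n}$ satisfy $\lambda+\mu=\tilde\lambda+\tilde\mu$ and
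\begin{equation}\label{between}
\min(\mu_b-\mu_a,\lambda_b-\lambda_a)\le\tilde\mu_b-\tilde\mu_a\le\max(\mu_b-\mu_a,\lambda_b-\lambda_a)\qquad(1\le a,b\le k).
\end{equation}
For every $\rho$ there is an explicit level-preserving injection from the skeps of type $(\mu,\lambda;\rho)$ to the skeps of type $(\tilde\mu,\tilde\lambda;\rho)$. Consequently
\[
C_{\lambda\mu}^{\nu,d}\le C_{\tilde\lambda\tilde\mu}^{\nu,d}\qquad\text{for all }\nu\in\Pi_{k,n}\text{ and }d\ge0 .
\]
\end{Thm}

\begin{proof}
The injection is a tropical Doob transform of the odd network. Given $H$ and $Y\in\R_{>0}^k$, let $\psi$ equal $1$ on the even vertices. On the odd vertices let it solve the Dirichlet problem $\psi(v_{2a-1})=Y_a$, with $L\psi=0$ off the boundary. Kirchhoff's forest formula \cite{chaiken} gives, for odd $p$,
\[
\psi(p)=\sum_\Phi c(\Phi)\,Y_{a(\Phi,p)}\Big/\sum_\Phi c(\Phi).
\]
Here $\Phi$ runs over the spanning forests of the odd network with exactly one boundary vertex in each tree, $c(\Phi)$ is the product of the conductances, and $v_{2a(\Phi,p)-1}$ is the boundary vertex in the tree of $p$. This is subtraction-free, so for $y\in\Z^k$ we may define $\cD_y(h)=h+[\psi](h,y)$.

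The map $\cD_y$ sends type $(\mu,\lambda;\rho)$ to type $(\mu+y,\lambda-y;\rho)$. The odd conductances of $H\psi$ are $c_{pp'}\psi(p)\psi(p')$, and for these $1/\psi$ solves the Dirichlet problem with data $1/Y$. Hence $\cD_y$ is a bijection on arrays with inverse $\cD_{-y}$.

We next compute $F_r(H\psi)$. Suppose that a holomorphic function vanishes at the odd boundary points. By \eqref{laplace} and the maximum principle it vanishes at all odd vertices, and then by \eqref{CR} it is constant on the even ones. By dimension, the $k$ odd boundary values can therefore be prescribed freely. So some holomorphic $g$ agrees with $\psi$ on the odd vertices. For large $N$, apply Proposition \ref{prop:moutard} first with $g+N\mathbf{1}_{\rm even}$ and then with $\mathbf{1}_{\rm odd}+N^{-1}\mathbf{1}_{\rm even}$. The second function is holomorphic for every $H$ and changes no $F_r$. The product of the two tends to $\psi$ as $N\to\infty$. With $E_a=Z_{2a}/Z_{2a-1}$, equations \eqref{moutard} and \eqref{laplace} give in the limit
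\begin{equation}\label{doob}
F_{2a}(H\psi)=F_{2a}(H),\qquad F_{2a-1}(H\psi)=F_{2a-1}(H)-E_a\,\frac{(L\psi)(v_{2a-1})}{Y_a}.
\end{equation}
So $\cD_y$ preserves every $[F_{2a}]$, and in particular the level.

The response matrix of a network is a Schur complement of its Laplacian. It is symmetric, with zero row sums and nonpositive entries off the diagonal \cite{CIM}. Thus
\[
(L\psi)(v_{2a-1})=\sum_{b\ne a}\Lambda_{ab}(Y_a-Y_b),\qquad\Lambda_{ab}=\Lambda_{ba}\ge0,
\]
where $\Lambda$ depends only on $H$. By \eqref{doob},
\[
F_{2a-1}(H\psi)=\sum_{b=1}^k G_{ab}\,\frac{Y_b}{Y_a},\qquad G_{ab}=E_a\Lambda_{ab}\ \ (b\ne a),\qquad \sum_{b=1}^kG_{ab}=F_{2a-1}(H).
\]
The left side of the first equation is positive for all $Y$, so letting $Y_a\to\infty$ shows $G_{aa}\ge0$. Hence $0\le G_{ab}\le F_{2a-1}(H)$ for all $a,b$. Together with $G_{ab}=(E_a/E_b)G_{ba}$ this gives
\[
F_{2a-1}(H\psi)\le\sum_{b=1}^k\frac{Y_b}{Y_a}\,\min\Bigl\{F_{2a-1}(H),\ \frac{E_a}{E_b}F_{2b-1}(H)\Bigr\}.
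\]

Now let $h$ be a skep of type $(\mu,\lambda;\rho)$. Put $\delta=\lambda-\mu$, so that $[E_a](h)=\delta_a$, and take $y=\tilde\mu-\mu$. Tropicalising the last inequality and using \eqref{trop}, we obtain
\[
[F_{2a-1}](\cD_yh)\le\max_b\bigl\{y_b-y_a-\max(0,\delta_b-\delta_a)\bigr\}.
\]
The right side is at most $0$ by \eqref{between}. So $\cD_yh$ is a skep of type $(\tilde\mu,\tilde\lambda;\rho)$ with the same level as $h$. The last claim follows from Theorem \ref{thm:LR}(i) with $\rho=\nu[d]$.
\end{proof}

Condition \eqref{between} holds whenever $\tilde\mu_a=\mu_a+f(\lambda_a-\mu_a)$ for a nondecreasing $1$-Lipschitz function $f:\Z\to\Z$. In particular, with all operations taken part by part, both
\[
\sigma_{\max(\lambda,\mu)}*\sigma_{\min(\lambda,\mu)}-\sigma_\lambda*\sigma_\mu
\qquad\text{and}\qquad
\sigma_{\lceil(\lambda+\mu)/2\rceil}*\sigma_{\lfloor(\lambda+\mu)/2\rfloor}-\sigma_\lambda*\sigma_\mu
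\]
are nonnegative combinations of the classes $q^d\sigma_\nu$.

Other positive formulae for these invariants are known. Buch, Kresch and Tamvakis \cite{BKT} identified them with structure constants of two-step flag varieties, which are counted by puzzles \cite{BKPT}. Fran\c{c}ois and Tarrago \cite{FT} derived from this a formula for products of unitary conjugacy classes as a sum of volumes of polytopes. Very recently Fei \cite{fei} obtained fusion polytopes and threshold levels in type $A$ from theta bases and Laurent phenomenon algebras. We therefore claim no priority for the existence of a polyhedral formula, and we have not determined how his polytopes relate to \eqref{skep} and \eqref{level}. On cylindric tableaux themselves, Morse and Schilling \cite{MS12} gave a positive rule when the shape has a cutting point or the weight has at most two parts; their crystals on affine factorisations \cite{MS16} also require restrictions. To our knowledge the rectification, the unrestricted rule and crystal on dimers, and Theorem \ref{thm:LPP} in positive degree are new.

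The plan of deducing a product rule from a piecewise linear associativity bijection and the Pieri rule is that of Knutson, Tao and Woodward \cite{KTW}. They use the octahedron recurrence, as does Speyer \cite{speyer}, whose proof of the classical inequalities also keeps the even half of a skep fixed. Our replacement of that recurrence by an electrical transformation was suggested by the work of Henriques and Speyer on the tropical cube recurrence \cite{HS}, and by the electrical Lie groups of Lam and Pylyavskyy \cite{LP}.

We leave two questions open. Littlewood-Richardson configurations are recognised here by running the rectification, and we do not know a criterion of lattice word type. We also do not know whether there is a crystal structure in which each $e_p$ changes only two adjacent rows of dimers.

\end{document}
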